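# One-Parameter Scaling of Conductance Distributions in Planar Random Resistor Networks

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

Planar resistor networks with an exponentially broad distribution of conductances are studied at sizes $L$ comparable to the disorder length $\xi_D$. For networks built on hexagonal cells, we prove that the whole distribution of the equivalent conductance has a limit that depends only on $x=L/\xi_D$ and on the shape of the sample. Apart from a constant factor, the limit is independent of the microscopic distribution and of the wiring of the cells. For $P(g)\sim g^{\mu-1}$ the disorder length is $(|\mu|/2)^{-4/3}$, all moments converge, and both signs of $\mu$ give the same scaling function. The limit crosses over from the law of a percolation threshold at small $x$ to self averaging at large $x$. The logarithm of the conductance has tails $\exp[-\Theta(xs^{4/3})]$, so the distribution is never log-normal.

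---

Hopping conduction and flow through porous rock are modelled by resistor networks whose elementary conductances spread over many decades. Critical path analysis [1] predicts that such a network conducts like the element $g_c$ at which percolation first occurs, and heuristic refinements supply a prefactor [2]. These arguments do not determine the distribution of the conductance $G$ of a finite sample.

Angulo and Medina [3] studied this distribution numerically on hierarchical lattices, with $P(g)\sim g^{\mu-1}$. They found a *disorder length* $\xi_D\sim|\mu|^{-\nu}$, where $\nu$ is the correlation length exponent of percolation. Their conductance data collapsed onto two functions of $L/\xi_D$, one for each sign of $\mu$. From simulations on Euclidean lattices, Strelniker et al. [4] later proposed that the entire distribution depends only on $L/\xi_D$ and is log-normal, with width proportional to $\xi_D/L$. To our knowledge, the existence of such a scaling function has not been proved.

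The rigorous results concern other regimes. Gaussian limits are known for a fixed microscopic distribution, on hierarchical [5] and Euclidean [6] lattices. High contrast homogenization bounds the homogenization length by a power of the contrast [7], which here is exponentially larger than $\xi_D$. The resistance of critical clusters of identical resistors also has a scaling limit [8].

Closest to this work is that of Garban, Pete and Schramm, who constructed the scaling limits of near-critical percolation [9] and of the minimal spanning tree [10], following a proposal of Camia, Fontes and Newman [11]. Those objects depend only on the ordering of the conductances. We use their picture of large clusters joined at a few pivotal sites, and show that it also controls Kirchhoff's equations when several bottlenecks compete.

Section I defines the networks and states the results. Section II proves them from known facts about planar percolation. Section III discusses their scope.

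## I. Hexagonal Lattices

Let $Q$ be a rectangle with horizontal and vertical sides. Tile the plane by regular hexagons of mesh $1/L$, in any orientation and in general position with respect to $Q$. The hexagons meeting $Q$ are called *cells*. Two cells are adjacent if their common side meets $Q$.

Choose a *motif*: a finite connected resistor network with six distinct terminals, one on each side of a hexagon. Each cell $v$ carries a translate of the motif, with all conductances multiplied by $g_v$. The $g_v$ are positive, independent and identically distributed. Adjacent cells share the terminal on their common side. The terminals on hexagon sides meeting the left and right sides of $Q$ form two electrodes, and $G$ is the conductance between them.

A six-armed star gives the triangular lattice with bond conductances $(1/g_u+1/g_v)^{-1}$, the triangular version of the site model of [4]. A ring of six resistors gives the kagome lattice.

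Write $t_v=\ln(g_v/g_c)$ and $p(s)=\mathbb P(t_v>s)$. A family of distributions indexed by $\varepsilon\to0$ is called *broad* if, for some $g_c=g_c(\varepsilon)$ and some constant $B$,

$$p(s)=\tfrac12-\varepsilon s+o(\varepsilon)\ \text{ for each fixed }s,\qquad |p(s)-\tfrac12|\le B\varepsilon(1+|s|)\ \text{ for all }s.\tag{1}$$

The distribution of [3],

$$P(g)=|\mu|g^{\mu-1},\qquad 0<g<1\ \text{ if }\mu>0,\qquad g>1\ \text{ if }\mu<0,\tag{2}$$

is broad as $\mu\to0$, with $g_c=2^{-1/\mu}$ and $\varepsilon=|\mu|/2$. Log-uniform and log-normal distributions of diverging width are also broad. In each case $\varepsilon=g_cP(g_c)$, the small parameter of [2]. We define

$$\xi_D=\varepsilon^{-4/3}.$$

Below, $\Rightarrow$ denotes convergence in law. There are two results.

1\) *For samples comparable to the disorder length*, the distributions collapse.

**Theorem 1.** *For every rectangle $Q$ and $x\in(0,\infty)$ there is a random variable $\Gamma_x(Q)$ with values in $(0,\infty)$, and for every motif there is a constant $\kappa>0$, such that for every broad family*

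$$\frac{G}{\kappa g_c}\Rightarrow\Gamma_x(Q)\qquad\text{as }\varepsilon\to0,\quad L/\xi_D\to x.\tag{3}$$

*The law of $\Gamma_x(Q)$ does not depend on the family, the motif or the orientation of the tiling. For the family (2), all moments of positive and negative order converge to finite limits.*

In particular, for either sign of $\mu$,

$$\langle G\rangle\sim\kappa\,2^{-1/\mu}F(x),\qquad F(x)=\mathbb E\,\Gamma_x(Q).$$

2\) *As $x$ varies*, the limit crosses over from percolation to self averaging. Let $T$ be the critical path value of the sample, that is, the maximum over left–right paths of the smallest $t_v$ on the path. It is known that $\varepsilon L^{3/4}T$ has a limit law $\tau$; see (P2) below.

**Theorem 2.** *Let $Q$ be the unit square. There are absolute constants $c,C>0$ such that:*

*(a) $\Gamma_x$ and $1/\Gamma_x$ have the same law.*

*(b) As $x\to0$, $\ x^{3/4}\ln\Gamma_x\Rightarrow\tau$.*

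*(c) As $x\to\infty$, $\ \Gamma_x\to1$ in probability. More precisely, $\mathbb E\big[(\Gamma_x-1)^2/(\Gamma_x+1)^2\big]\le Cx^{-c}$.*

*(d) For each $x$ and all sufficiently large $s$,*

$$e^{-Cxs^{4/3}}\le\mathbb P(\ln\Gamma_x>s)\le e^{-cxs^{4/3}}.$$

Thus the collapse seen in [3,4] is asymptotically exact on these lattices, and the two curves of [3] become one. The log-normal form of [4] fails in the tails at every $x$, and the width of $\ln G$ at small $x$ is of order $x^{-3/4}$ rather than $x^{-1}$. Tails with exponent $4/3$ were previously known for $\tau$ itself [12].

## II. Scaling at the Disorder Length

We first treat a variant $M$ of the conductance in which each cell acts as a single resistor. We show that $M$ is governed by a tight number of cells, and that the network they form can be read from finitely many crossing events. We then reduce $G$ to $M$.

Throughout, $g_c=1$ and

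$$y=\varepsilon L^{3/4}=(L/\xi_D)^{3/4}.$$

Constants $c,C$ may depend on $Q$, $B$ and the motif. In the proof of Theorem 1 they may also depend on $x$.

### Percolation background

We use four facts about percolation on the hexagons. In (P1), (P3) and (P4), lengths are in lattice units.

**(P1)** At density $1/2$, the probability of four alternating arms from a hexagon to distance $R$ is asymptotic to a constant times $R^{-5/4}$ [13, Theorem 1.3]. Between radii $r$ and $R$, four alternating arms have probability of order $(r/R)^{5/4}$, and six have probability at most $C(r/R)^2$. At density $p<1/2$, a rectangle of fixed shape and size $R$ is crossed with probability at most $C\exp[-cR(\frac12-p)^{4/3}]$ [13,14].

**(P2)** Couple all densities monotonically. Take finitely many *quads* $D_i$ (polygons with two marked boundary arcs) and densities $\frac12-(\lambda_i+o(1))L^{-3/4}$. The indicators that $D_i$ is crossed at the $i$th density converge jointly in law as $L\to\infty$. The limit is independent of the position and orientation of the tilings. Each limiting probability has the form $\mathbb P(\tau(D_i)>\lambda_i)$, where $\tau(D_i)$ is finite, has no atoms and is unbounded in both directions [9,12].

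**(P3)** Let the hexagons be independently open, closed or undecided, the first two states each having probability at least $\frac12-\delta$. Let $r<R\le A\delta^{-4/3}$. The probability that *some* choice of the undecided states gives four alternating arms from $r$ to $R$ is at most $C_A(r/R)^{5/4}$ ([9, Lemma 8.4], [10, Sec. 1.3]).

The corresponding bound for one open arm in a half-plane holds with exponent $3/10$. Indeed, the critical exponent is $1/3$ [15]. Hence, for a large fixed $b$, a half-annulus with radii $r$ and $br$ is crossed with probability below $(2b)^{-3/10}$. By (P2) this persists at density $\frac12+\delta$ when $r$ is large and $\delta r^{3/4}$ is small. Multiplying over disjoint half-annuli gives the bound.

**(P4)** At density $1/2$, explore all interfaces inward from the boundary of a square centred at $v$, down to radius $R$. If exactly four arrive, the unexplored domain around $v$ is bounded by four alternately open and closed paths, called *faces*. Condition the interior on $v$ being pivotal for a connection between the open faces. Then the colours within distance $r$ of $v$ have a law within $C(r/R)^c$, in total variation, of their law under a fixed measure $\Pi$. Here $\Pi$ is the limit of critical percolation conditioned on four alternating arms from $v$ to a large distance.

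This is the coupling property of [16, Sec. 3]. That coupling makes the faces induced at radius $r$ identical. Continuing the arms from there to $v$ reweights both laws by the same function of these faces, and by (P1) this function is at most a constant times its mean.

### Extremal conductance

For weights $w_v\in[0,\infty]$ and a family $\mathcal P$ of sets of cells, let

$$M(\mathcal P;w)=\inf\Big\{\sum_vw_v\rho_v^2:\ \rho\ge0,\ \ \rho(\gamma):=\sum_{v\in\gamma}\rho_v\ge1\ \text{ for all }\gamma\in\mathcal P\Big\},$$

with $0\cdot\infty=0$. This is the reciprocal of a discrete extremal length [17]. We call such $\rho$ *admissible*, and the sum its *energy*. Since one may take $\rho\le1$, compactness shows that $M$ is continuous in $w$.

Write $M(w)$ for the family of left–right paths, $M^*(w)$ for the top–bottom paths, and $M=M(g)$. Then

$$cM\le G\le CM.\tag{4}$$

For the first inequality, take $\rho_v$ to be the oscillation of the potential over the terminals of $v$. For the second, take as trial potential the $\rho$-distance from the left electrode, truncated at 1.

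Suppose $\rho$ is admissible for the paths joining two sets, and let $\sigma\ge0$. Then some cut $Z$ between these sets satisfies

$$\sigma(Z)\le\sum_v\rho_v\sigma_v.\tag{5}$$

To see this, let $d(v)$ be the least $\rho$-length of a path from the first set to $v$. Each set $\{v:d(v)-\rho_v\le s<d(v)\}$ with $0<s<1$ is a cut, and we average over $s$.

The cuts between left and right are exactly the sets containing a top–bottom path. This yields the classical duality

$$M^*(1/w)=1/M(w).\tag{6}$$

Indeed, for finite positive weights, (5) and Cauchy–Schwarz give $M(w)M^*(1/w)\ge1$. Conversely, let $\rho$ be optimal for $M(w)$. The indicator of any cut $Z$ is admissible, so optimality gives $\sum_{v\in Z}w_v\rho_v\ge M(w)$. Hence $w\rho/M(w)$ is admissible for $M^*(1/w)$, with energy $1/M(w)$. Continuity covers all other weights.

### Relevant cells

Fix $k\ge1$. Call a cell *open* if $t_v>k$, *closed* if $t_v\le-k$, and a *window* cell otherwise. For a set $S$ of window cells, let $f_k(S)=1$ if $S$ together with the open cells contains a left–right path, and $f_k(S)=0$ otherwise. A window cell is *relevant* if $f_k$ depends on it. Let $N_k$ be the number of relevant cells.

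Let $M_k$ be obtained from $M$ by giving open cells weight $\infty$ and closed cells weight $0$. Equivalently,

$$M_k=M\big(\{\text{minimal }S\text{ with }f_k(S)=1\};\,g\big).\tag{7}$$

Only relevant cells occur in (7).

**Lemma 1.** *Let $d_v$ be the larger of $1/L$ and the distance from $v$ to $\partial Q$. Then*

$$\mathbb P(v\text{ is relevant})\le C(1+yk)^3L^{-2}d_v^{-19/20},\qquad \mathbb EN_k\le C(1+yk)^3.\tag{8}$$

*If $u\ne v$, $\ d_u,d_v\ge\theta$ and $yk\le A$, then*

$$\mathbb P(u\text{ and }v\text{ are relevant})\le C_{\theta,A}\,L^{-4}|u-v|^{-5/4}.\tag{9}$$

*Proof.* Apply (P3) with $\delta=2B\varepsilon k$. It is valid up to the macroscopic distance $\ell=c(1+yk)^{-4/3}$.

A relevant cell $v$ is a window cell, which has probability at most $CykL^{-3/4}$. It is also pivotal for some choice of the other window states. This requires four alternating arms to distance $\min(d_v,\ell)$, which has probability at most $C(L\min(d_v,\ell))^{-5/4}$.

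If $d_v<\ell$, it further requires an open half-plane arm around the nearest boundary point, from distance $Cd_v$ to $\ell$. This has probability at most $C(d_v/\ell)^{3/10}$.

These events involve disjoint sets of cells, and the product of their probabilities is at most $Cyk\,\ell^{-5/4}L^{-2}d_v^{-19/20}$. This gives the first bound. The second follows by summation, since $19/20<1$.

For (9), put $r=|u-v|$. Both cells are in the window, and each has four arms to distance $c_\theta r$. If $r$ is small, there are also four arms around the pair from $2r$ to $c_\theta$. The resulting bound is $C(L^{-3/4})^2(Lr)^{-5/2}r^{5/4}$. ∎

Set $\phi(m)=m/(1+m)$ on $[0,\infty]$, so that

$$|\phi(m)-\phi(m')|\le\min\big(|m-m'|,\,|1/m-1/m'|\big).$$

**Lemma 2.** *For integers $k\ge1$,*

$$\mathbb E|\phi(M)-\phi(M_k)|\le C(1+yk)^3e^{-k}.\tag{10}$$

*For real $k\ge1$ and $s>0$,*

$$\mathbb P\big(|T|<k,\ |\ln M-T|>s\big)\le C(1+yk)^3e^{-s}.\tag{11}$$

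*Proof.* Consider weights that are infinite on $\{t>j\}$ and zero on $\{t\le-j\}$. As in (7), only the $N_j$ relevant cells matter, and $\rho\le1$ on them. So raising some window weights from $0$ to at most $\eta$ increases $M(w)$ by at most $\eta N_j$. The dual crossing has the same relevant cells. By (6), lowering some window weights from $\infty$ to at least $1/\eta$ therefore increases $1/M(w)$ by at most $\eta N_j$.

One operation of each kind leads from $M_k$ to $M_{k+1}$. Thus $|\phi(M_{k+1})-\phi(M_k)|\le2e^{-k}N_{k+1}$. Summing and using (8) gives (10).

Now let $|T|<k$. Give weight $\infty$ to the cells with $t>T$ and weight $0$ to the rest. The former contain no crossing, so $M(w)=0$. Restore the layers $T-i-1<t\le T-i$ successively, for $i=0,1,\dots$. The final weights dominate $g$, so

$$M\le e^TU,\qquad U=\sum_{i\ge0}e^{-i}N_{k+i+1}.$$

The dual argument gives $1/M\le e^{-T}U$. Since $\mathbb EU\le C(1+yk)^3$, Markov's inequality gives (11). ∎

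### Reading the network from crossings

In the next two lemmas, $\varepsilon\to0$ and $L/\xi_D\to x$. Divide $Q$ into $n$ equal vertical strips. A *profile* $h$ assigns a real level to each strip. Call $v$ *$h$-open* if $t_v$ exceeds the level of the strip nearest its centre. Let $X_h$ be the indicator of an $h$-open left–right path.

The next lemma is a gluing statement in the spirit of Schramm and Smirnov [18]. It has a short proof because our pieces are allowed to overlap.

**Lemma 3.** *For finitely many profiles, the $X_h$ converge jointly in law. The limit depends only on $x$, $Q$ and the profiles.*

*Proof.* We approximate $X_h$ by a fixed function $Y_h$ of finitely many quad crossings, each at a single level. Choose $k$ larger than the absolute values of all the levels.

Draw $m+1$ vertical lines at spacing $\beta$, the first and last being the sides of $Q$. For a rectangle $V$ between two lines, let $h_V$ be the highest level of a strip within distance $\beta$ of $V$. Divide the lines into intervals of length $r_0$, and fix $r_1$ with $r_0\ll r_1\ll\beta$.

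Set $Y_h=1$ if there are pairs of intervals $(I_i,J_i)$, $0\le i\le N$, with the following properties, and set $Y_h=0$ otherwise.

- (i) $I_0$ is on the left side and $J_N$ is on the right side. For $i\ge1$, $J_{i-1}$ and $I_i$ are on the same interior line.
- (ii) $I_i$ and $J_i$ are on consecutive lines, and an $h_V$-open path joins them in the rectangle $V$ between these lines.
- (iii) For $i\ge1$, either $\operatorname{dist}(I_{i-1},J_i)\le r_1$, or an $h_V$-open path joins $I_{i-1}$ to $J_i$ in the rectangle $V$ of width $2\beta$ centred on the line of $I_i$.

Only finitely many quads are involved. By (1), level $s$ corresponds to density $\frac12-(sx^{3/4}+o(1))L^{-3/4}$. Hence the $Y_h$ converge jointly by (P2).

*Suppose $X_h=1$.* Then some $h$-open crossing uses only open and relevant cells. Assume that no relevant cell lies within $4\beta$ of a boundary between strips. By (8), this fails with arbitrarily small probability when $m$ is large. The crossing is then $h_V$-open within every rectangle $V$ used above.

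Trim the crossing so that it meets the two sides only at its ends. Let $(I_i,J_i)$ contain the endpoints of its successive passages from one line to a different line. Between the start of one passage and the end of the next, it stays in a rectangle of width $2\beta$. So (i)–(iii) hold and $Y_h=1$.

*For the converse we need a gluing event.* For $r<r'\le\beta/2$, let $\mathcal J(r,r')$ be the event that the following holds for each level $s$ of the profiles and each $z\in Q$ on an interior line:

> Any two $s$-open paths in $Q$ that come within $r$ of $z$ and reach distance $r'$ from $z$ are joined by an $s$-open path in $Q$ staying within $r'$ of $z$.

Take $r\ll u\ll r'$. A failure within $2u$ of the top or bottom requires a half-plane arm from $3u$ to $r'/2$ at an endpoint of a line. Any other failure requires four alternating arms from $2r$ to $u$ around one of $Cm/r$ fixed points. By (P3),

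$$\limsup\mathbb P\big(\mathcal J(r,r')\text{ fails}\big)\le C_k\,m\big[(u/r')^{3/10}+r^{-1}(r/u)^{5/4}\big].$$

Letting first $r$ and then $u$ tend to zero shows that the left side vanishes as $r\to0$. We may therefore choose $r_1$, and then $r_0$, so that $\mathcal J(3r_1,\beta/2)$ and $\mathcal J(2r_0,r_1/2)$ hold with probability as close to 1 as we wish.

*Suppose these two events hold and $Y_h=1$.* Consider two consecutive paths from (ii). In the first case of (iii), the first event joins them. In the second case, the second event joins each of them to the path from (iii). No joint is needed at $I_0$ or $J_N$, where the path from (iii) already reaches a side of $Q$. By the definition of $h_V$, all these paths and joints are $h$-open. Thus $X_h=1$.

So $\limsup\mathbb P(X_h\ne Y_h)$ can be made arbitrarily small, and the lemma follows. ∎

**Lemma 4.** *$M$ converges in law to a variable $\Gamma_x(Q)\in(0,\infty)$ whose law depends only on $x$ and $Q$.*

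*Proof.* Fix integers $k$ and $q$. Round each window label $t_v$ up to a multiple of $1/q$. This changes $M_k$ by a factor of at most $e^{1/q}$.

By Lemma 1, the probability that some strip contains two relevant cells has upper limit at most

$$C_k\theta^{1/20}+C_{k,\theta}\iint_{z,z'\text{ in the same strip}}|z-z'|^{-5/4}\,dz\,dz'.$$

The kernel is integrable in the plane. So this is arbitrarily small if we take $\theta$ small and then $n$ large.

Suppose each strip has at most one relevant cell. Consider the finite table of values $X_h$, over all profiles with levels in $q^{-1}\mathbb Z\cap[-k,k]$. We have

$$X_h=f_k(\{v\text{ relevant}:v\text{ is }h\text{-open}\}).$$

The table depends on the level of a strip exactly when that strip contains a relevant cell. The level at which the dependence occurs is the rounded label of that cell. The entries with all levels equal to $\pm k$ give $f_k$. By (7), the rounded $M_k$ is therefore a function of the table, and this function does not depend on $L$.

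By Lemma 3 and (10), $\phi(M)$ is thus approximated arbitrarily well, in probability, by sequences whose limit laws depend only on $x$, $Q$ and the approximation parameters. Hence $\phi(M)$ converges in law, and its limit depends only on $x$ and $Q$. Finally $yT\Rightarrow\tau(Q)$ by (P2), so $\ln M$ is tight by (11). ∎

### The Kirchhoff network

*Proof of (3).* Now take $k=\ln^2L$. Let $G_k$ be the Kirchhoff conductance with open cells short-circuited and closed cells removed. Then

$$|\phi(G)-\phi(G_k)|\le CL^6e^{-k}\to0.\tag{12}$$

Indeed, the unit current of the short-circuited network extends through the open cells, along spanning trees, with at most $CL^2$ in each resistor. So short-circuiting changes the resistance by at most $CL^6e^{-k}$. Potentials lie in $[0,1]$, so removing the closed cells then changes the conductance by at most $CL^2e^{-k}$.

*Step 1: the surroundings of a relevant cell.* Use lattice units, and let $S_j$ be the square of radius $R_j=L^{j/30}$ around $v$, for $j=1,2,3$. Call a window cell $v$ *regular* if:

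- (A) the square of radius $3R_3$ around $v$ lies in the sample and contains no other window cell;
- (B) exactly four interfaces cross $S_3\setminus S_2$;
- (C) $v$ is pivotal for the connection between the resulting open faces;
- (D) exactly two open clusters of $S_1\setminus\{v\}$ join $v$ to $\partial S_1$.

We claim that all relevant cells are regular with probability tending to 1. By (8), we may ignore cells within $L(\ln L)^{-140}$ of the boundary.

Given the window cells and their labels, the other cells are independently open with probability $\frac12+O(kL^{-3/4})$. On $O(R_3^2)$ cells, this law has density $1+O(L^{-1/2})$ with respect to critical percolation.

A second window cell near $v$ has probability at most $CR_3^2kL^{-3/4}\le R_3^{-5/4}L^{-1/40}$. If (A) holds and $v$ is relevant, there are four alternating arms from $v$ to $\partial S_3$, and (B) implies (C). Failure of (B) then requires six arms in $S_3\setminus S_2$, and failure of (D) requires six arms in $S_1$. By (P1), these situations have probability at most

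$$CR_2^{-5/4}(R_2/R_3)^2+CR_1^{-2}(R_1/R_3)^{5/4}\le CR_3^{-5/4}L^{-1/40}.$$

Independently, $v$ must be in the window and must have four arms, in the sense of (P3), from $4R_3$ to $L(\ln L)^{-140}$. This has probability at most $L^{-3/4}(R_3/L)^{5/4}(\ln L)^C$. Summing over $CL^2$ cells gives $L^{-1/40}(\ln L)^C\to0$, which proves the claim.

*Step 2: reduction to single resistors.* Let $v$ be regular. Any open cluster touching $v$, other than the two in (D), is enclosed by $v$ and closed cells. So $v$, together with these enclosed clusters, acts as a single resistor between the two large clusters. Its conductance is $a_vg_v$. The *mark* $a_v$ is determined by the colours in $S_1$, and it lies in a finite set of positive numbers fixed by the motif.

Suppose all relevant cells are regular. Either short-circuit all irrelevant window cells or remove them all. In both cases we obtain an ordinary network whose resistors are the relevant cells, and in which a set $S$ of resistors joins the electrodes exactly when $f_k(S)=1$.

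By Duffin's theorem [17], the conductance of an ordinary network equals $M(\mathcal P;w)$, where $\mathcal P$ consists of the sets of resistors joining the electrodes and $w$ gives their conductances. The two networks therefore have the same conductance. By Rayleigh monotonicity $G_k$ lies between them. Hence

$$G_k=M_k(ag),\tag{13}$$

where the right side is (7) with weights $a_vg_v$.

*Step 3: the marks are asymptotically independent.* For each cell satisfying (A) and (B), let $D_v$ be the unexplored domain inside its faces. These domains are disjoint. Let $\mathcal F$ record the window cells and their labels, the faces, which cells satisfy (A)–(C), and all colours outside the domains $D_v$ of those cells.

Given $\mathcal F$, the interiors of these domains are independent, and each is conditioned only on (C). Moreover $f_k$ is determined by $\mathcal F$. This is because a crossing can enter $D_v$ only through the open faces, and these are joined inside $D_v$ exactly when $v$ is used.

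Under $\Pi$, condition (D) fails at radius $R$ with probability at most $CR^{-3/4}$, by (P1). Once it holds, the mark does not change at larger radii. So $\Pi$ defines a mark $a$. By (P4) and the density bound of Step 1, the conditional law of each $a_v$ is within $CL^{-c}$ of the law of $a$ in total variation. Here a failure of (D) counts as a disagreement.

We can therefore construct independent copies $a'_v$ of $a$, one for every cell and independent of $\mathcal F$, such that $a'_v=a_v$ at all relevant cells. The exceptional probability is at most $o(1)+CL^{-c}\,\mathbb EN_k$, which tends to zero.

Now $M_k(a'g)$ is a function of $\mathcal F$ and $a'$. It thus has the same law as if $a'$ were independent of all the $g_v$. In that case, the bound $\rho\le1$ and (6) give $|\phi(M_k(a'g))-\phi(M(a'g))|\le CL^2e^{-k}$.

*Step 4: the marks only change the scale.* Define

$$\kappa=\exp\big(\mathbb E_\Pi\ln a\big).\tag{14}$$

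For $a$ independent of $g$,

$$\mathbb P\big(\ln(ag/\kappa)>s\big)=\mathbb E\,p(s-\ln a+\ln\kappa)=\tfrac12-\varepsilon s+o(\varepsilon).$$

The second condition in (1) holds with a larger $B$. So $ag/\kappa$ is again a broad family, with the same $\varepsilon$. Lemma 4 gives $M(a'g)/\kappa\Rightarrow\Gamma_x(Q)$. Together with (12) and (13), this proves (3). ∎

### Blocks and moments

Tile the plane by square blocks $b$ of side $\ell\ge10/L$. The ring of eight blocks around $b$ is covered by four $\ell\times3\ell$ rectangles. Let $K_b$ be the sum of their extremal conductances in the short direction, and let $\sigma_b$ be the maximum of the four optimal functions. Then $\sigma_b$ has energy at most $K_b$, and it gives length at least 1 to every path crossing the ring.

**Lemma 5.** *Suppose $\mathbb P(K_b>\Lambda)\le\eta$ for all $b$. Let $n\ge10$, and let $\mathcal P$ be a family of paths of diameter at least $n\ell$ in a square of side $An\ell$. Then*

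$$\mathbb P\big(M(\mathcal P;g)>C_A\Lambda\big)\le C_An^2(C\eta)^{n/64}.$$

*Proof.* Call $b$ bad if $K_b>\Lambda$, and good otherwise. Each path in $\mathcal P$ meets all the blocks of a self-avoiding chain of $\lceil n/2\rceil$ touching blocks, and it crosses the ring of each. There are at most $C_An^28^{n/2}$ such chains.

Blocks whose coordinates agree modulo 4 are independent. If half of a chain is bad, it contains at least $n/64$ independent bad blocks, which can be chosen in at most $2^n$ ways. A union bound gives the stated probability.

If no chain is half bad, then $\rho=(4/n)\sum_{b\text{ good}}\sigma_b$ is admissible. The sum runs over at most $C_An^2$ blocks, and the supports have bounded overlap. So the energy is at most $C_A\Lambda$. ∎

*End of the proof of Theorem 1.* Consider the family (2) and any fixed rectangle. We claim that $\mathbb P(|T|\ge s/2)\le Ce^{-s}$, uniformly for small $\mu$.

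For $s\le8/|\mu|$ we have $\frac12-p(s/2)\ge c\varepsilon s$, so (P1) bounds $\mathbb P(T\ge s/2)$ by $Ce^{-cs^{4/3}}$. For larger $s$ we have $p(s/2)\le e^{-|\mu|s/2}$, and counting paths gives the bound $CL(6e^{-|\mu|s/2})^{cL}$. This suffices because $L|\mu|\to\infty$. The lower tail follows by duality, since $g\mapsto1/g$ turns $\mu$ into $-\mu$.

Now (11) with $k=s/2$ gives $\mathbb P(|\ln M|>s)\le Ce^{-s/3}$. Apply this to the rectangles of blocks whose side is $1/n$ times the width of $Q$. Lemma 5 then yields

$$\mathbb P(M>Ce^s)\le C_ne^{-ns/192}$$

for every fixed $n\ge10$. All positive moments of $M$ are therefore bounded, and by (6) so are all negative moments. By (4) the same holds for $G$. Convergence in law thus implies convergence of all moments. ∎

### The crossover

*Proof of Theorem 2.* By Lemma 4 we may work with $M$, and take $t_v$ uniform on $[-1/(2\varepsilon),1/(2\varepsilon)]$. Then $g$ and $1/g$ have the same law. The limit $\varepsilon\to0$ is always taken first.

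(a) For a square, $M^*$ is $M$ for the tiling rotated through a right angle. The claim follows from (6) and Lemma 4.

(b) Let $y\le1\le A$, and take $k=A/y$ in (11). For any $\eta>0$,

$$\mathbb P\big(|y\ln M-yT|>\eta\big)\le\mathbb P(|yT|\ge A)+CA^3e^{-\eta/y}.$$

Let $\varepsilon\to0$, then $x\to0$, then $A\to\infty$. Since $yT\Rightarrow\tau$, the claim follows. This argument applies to every rectangle.

(c) We use a version of Widman's hole-filling argument [19]. Let $\rho$ be optimal for $M$, and fix $z\in Q$ and $r\le1/10$. Let $I_r$ be the set of cells meeting the square of radius $r$ around $z$, and let $E_z(r)$ be the energy of $\rho$ in $I_r$.

Let $\mathcal P$ be the paths in $Q$ crossing the annulus with radii $2r$ and $3r$, using only cells that meet it. Put $K=M(\mathcal P;g)$, with optimal function $\sigma$, and put $K^*=M(\mathcal P;1/g)$. Apply (5) to the optimal function for $K^*$. By Cauchy–Schwarz, the annulus contains a cut $Z$ with

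$$\rho(Z)^2\le K^*\,[E_z(4r)-E_z(r)].$$

We may take $Z$ connected. This holds because a closed set that separates two connected subsets of a rectangle has a component that separates them.

We claim that $\rho'=\rho\,\mathbf 1_{I_r^c}+\rho(Z)\sigma$ is admissible. A left–right path $\gamma$ that meets $I_r$ crosses the annulus, so $\rho'(\gamma)\ge\rho(\gamma\setminus I_r)+\rho(Z)$. This is at least 1, because $(\gamma\setminus I_r)\cup Z$ contains a left–right path. To find one, keep the parts of $\gamma$ before its first visit and after its last visit to $Z$, and join them through $Z$. If either part meets $I_r$, then $Z$ itself touches the corresponding side of $Q$, and that part can be dropped.

Let $M^{z,r}$ be the value of $M$ when $I_r$ is given infinite weight. Since $\rho'$ vanishes on $I_r$,

$$M\le M^{z,r}\le M-E_z(r)+(1+2KK^*)\,[E_z(4r)-E_z(r)].$$

Whenever $K$ and $K^*$ are bounded by a constant, it follows that

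$$E_z(r)\le(1-c)E_z(4r),\qquad M^{z,r}-M\le CE_z(4r).\tag{15}$$

Now let $x$ be large. Divide the cells into $O(x)$ groups, using squares of side $r_0=x^{-1/2}$, and choose a point $z\in Q$ in each square. Use blocks of side $\ell=1/x$, which is one disorder length. By Lemma 4, a fixed $\Lambda$ makes $\eta$ in Lemma 5 as small as we like.

Hence, except with probability $Ce^{-c\sqrt x}$, the bounds (15) hold at all these points and all radii $4^jr_0\le1/10$. On this event, iteration gives $E_z(4r_0)\le Cx^{-c}M$, while bounded overlap gives $\sum_zE_z(4r_0)\le CM$.

Resampling the group at $z$ raises $\phi(M)$ by at most $(M^{z,r_0}-M)/M$. The Efron–Stein inequality bounds the variance by the expected sum of the squared positive parts of these changes. Therefore

$$\operatorname{Var}\phi(M)\le Cx^{-c}+Cxe^{-c\sqrt x}.$$

This bound passes to the limit. By (a), $\mathbb E\phi(\Gamma_x)=1/2$, which proves (c).

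(d) Take blocks of side $\ell=1/n$, where $n=x(s/A)^{4/3}$. In units of the disorder length, their side is $(A/s)^{4/3}$. Let $\Gamma'$ be the limiting conductance of one of their rectangles. By (b), as $s\to\infty$,

$$(A/s)\ln\Gamma'\Rightarrow\tau',$$

where $\tau'$ is the threshold variable of a $1\times3$ rectangle.

For the upper bound, fix $A$ so large that $\mathbb P(\tau'\ge A/2)$ is small. For large $s$, Lemma 5 applies with $\Lambda=4e^{s/2}$ and $C\eta\le e^{-64}$. It gives $\mathbb P(\Gamma_x>Ce^{s/2})\le Cn^2e^{-n}$, which implies the claim.

For the lower bound, take $A=1$. Since $\mathbb P(\tau'<-2)>0$, each rectangle has conductance below $e^{-2s}$ with probability at least $c$. These events are decreasing. By the Harris inequality, they hold for all the rectangles of a central column of blocks with probability at least $e^{-Cn}$.

Every left–right path crosses the ring of some block in this column. Taking the maximum of the corresponding $\sigma_b$ gives $M\le Cne^{-2s}$, which is less than $e^{-s}$ for large $s$. Passing to the limit and using (a) completes the proof. ∎

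## III. Discussion

The proof gives a precise form to critical path analysis at the disorder length. To any prescribed accuracy, a sample is a finite network. Its nodes are large clusters of good conductors, and its resistors are isolated cells whose conductances are within a bounded factor of $g_c$. The internal resistance of the clusters drops out, which is why $\nu=4/3$ appears but the conductivity exponent of percolation does not.

Universality has a similarly simple origin. Near $g_c$, the values of $\ln g$ have an asymptotically constant density. The wiring around each bottleneck adds an asymptotically independent shift to $\ln g$, and only the mean shift survives. This gives formula (14) for $\kappa$. For the star with unit arms, the marks are $1/2$, $2/3$, $3/4$ and $1$.

Three questions are not settled here. First, the disorder is attached to hexagonal cells, because the results of [9,13] are proved for that lattice. Independent bonds on the square lattice would need the analogous inputs, and the method does not extend to three dimensions. Second, Theorem 2(c) proves self averaging but not a Gaussian shape. We expect $x\ln\Gamma_x$ to become Gaussian as $x\to\infty$, as the simulations of [3,4] suggest. Third, we have not treated networks diluted to the percolation threshold, where [3] reports a different divergence of the disorder length.
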